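\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{SST}{Surface Subgroup Theorem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Every normal foam has a cell with at least 14 faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose Euclidean 3-space is divided into cells of comparable sizes, with the combinatorial structure of a foam. Then some cell has at least $14$ faces, and Kelvin's foam shows that this bound is sharp. No periodicity, convexity or equilibrium condition is assumed.

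The same bound holds in every 3-manifold whose fundamental group contains a surface group. Hence a closed 3-manifold which can be triangulated with all vertex degrees at most $13$ has virtually free fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $E^3$ for Euclidean 3-space and $T^3$ for the 3-torus. All 3-manifolds are connected and without boundary, and all triangulations are simplicial. In Kelvin's foam \cite{Th} every cell has $14$ faces, and in the Weaire--Phelan foam \cite{WP} the cells have $12$ or $14$ faces. This paper answers the question below.

Can space be filled by a foam in which every cell has fewer than $14$ faces?

The answer is known to be negative under extra hypotheses. Kusner \cite{Ku} proved that if the films of a periodic foam are minimal surfaces in equilibrium, then the average number of faces of a cell is at least $13.39$. Delgado-Friedrichs and O'Keeffe \cite{DO} found by computer enumeration that $14$ faces are necessary when a space group permutes the cells transitively. Recently Lee, Lim and Nevo \cite{LLN} proved that the $15$-vertex triangulation of $T^3$ in \cite{KL} has the least possible number of vertices. Dually, a foam in $T^3$ has at least $15$ cells.

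As far as we know, the general question has been open even for periodic foams. It cannot be decided by averaging, since by a result of Luo and Stong \cite{LS} every rational number greater than $8$ is the average number of faces for some foam in $T^3$.

\begin{definition}
A \emph{foam}, or simple tiling, in a 3-manifold is a cell decomposition homeomorphic to the dual decomposition of a triangulation.
\end{definition}

So three cells meet along each edge, four meet at each vertex, and two cells share at most one face. The number of faces of a cell is the \emph{degree} of the dual vertex, that is, its number of neighbours.

\begin{definition}
A foam in $E^3$ is \emph{normal} if there are constants $a,b>0$ such that each cell contains a ball of radius $a$ and has diameter at most $b$.
\end{definition}

Every periodic foam is normal. By a \emph{surface group} we mean the fundamental group of a closed orientable surface of genus at least $1$. Our results are Theorem \ref{normal}, which answers the question in $E^3$, and Theorem \ref{group}, which answers it in a large class of 3-manifolds.

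\begin{theorem}\label{normal}
Every normal foam in $E^3$ has a cell with at least $14$ faces.
\end{theorem}

\begin{theorem}\label{group}
Suppose $M$ is a 3-manifold and $\pi_1(M)$ contains a surface group. Then every triangulation of $M$ has a vertex of degree at least $14$. Equivalently, every foam in $M$ has a cell with at least $14$ faces.
\end{theorem}

The proofs are modelled on the argument of Schoen and Yau \cite{SY} that positive scalar curvature excludes stable minimal surfaces of positive genus. Here the bound $13$ on the degrees plays the role of positive scalar curvature. As in the theory of Jaco and Rubinstein \cite{JR}, area is measured by the number of edges crossed.

In \S2 we divide the vertices into two sides in a stable way and decompose the interface into polygons. In \S3 we push the interface in both directions and estimate the two resulting areas, which replaces the second variation formula. In \S4 a discharging argument shows that the local terms in this estimate have a definite sign. Both theorems are deduced in \S5, together with the following

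\begin{corollary}\label{free}
If a closed 3-manifold $M$ has a triangulation with all vertex degrees at most $13$, then $\pi_1(M)$ is virtually free.
\end{corollary}

A vertex of degree $14$ and its neighbours are $15$ distinct vertices, so Theorem \ref{group} also implies the theorem of \cite{LLN}.

\begin{example}
Kelvin's foam and its quotients in $T^3$ show that $14$ is sharp in both theorems. Normality cannot simply be omitted from Theorem \ref{normal}. The union of the 4-simplices $\{i,i+1,\dots,i+4\}$, $i\geq 1$, has boundary homeomorphic to $E^3$, and every vertex of this boundary has degree at most $8$.
\end{example}

The analogy with scalar curvature leads to two further statements, which we do not prove.

\begin{conjecture}
(1) Theorem \ref{normal} holds for every foam in $E^3$ whose cells have bounded diameters.

(2) Only finitely many prime closed 3-manifolds have a triangulation with all vertex degrees at most $13$.
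\end{conjecture}

\section{Stable cuts and their polygons}

In \S2--\S4, $X$ is a triangulated 3-manifold in which every vertex has degree at most $13$. The link $\lk(u)$ of a vertex is a 2-sphere and the link $\lk(uv)$ of an edge is a cycle. Chains have coefficients in $\mathbb{Z}_2$. For a set $S$ of vertices, $e(S)$ is the number of edges with both ends in $S$.

\begin{definition}
A \emph{cut} is a partition of the vertices into two sides $A$ and $B$. An edge is \emph{crossing} if its ends lie on different sides, and the \emph{weight} of the cut is the number of crossing edges. Let $d(u)$ be the number of crossing edges at $u$. The cut is \emph{stable} if every finite set $S$ contained in one side satisfies
\begin{equation}\label{stable}
2\sum_{u\in S}d(u)+2e(S)\leq \sum_{u\in S}\deg(u).
\end{equation}
\end{definition}

Inequality \eqref{stable} says that moving $S$ to the other side does not lower the weight. We fix a stable cut $(A,B)$ of finite weight $m$. Then $d(u)\leq \deg(u)/2$, so $d(u)\leq 6$.

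For a vertex $u$, take the subcomplex of $\lk(u)$ spanned by the vertices on the side opposite to $u$, and delete its isolated vertices. Call the result $\Lambda(u)$. It is a proper subcomplex of $\lk(u)$. We say $u$ is \emph{active} if $\Lambda(u)\neq\emptyset$.

A vertex of $\Lambda(u)$ is an \emph{inner vertex of} $u$ if it lies in the interior of $\Lambda(u)$ in the sphere $\lk(u)$. Otherwise it is a \emph{rim vertex of} $u$. Let $p(u)$ and $k(u)$ be the numbers of inner and rim vertices, so that $k(u)+p(u)\leq 6$.

Let $uv$ be a crossing edge. If $\lk(uv)$ has vertices on both sides, then each of $u,v$ is a rim vertex of the other. If $\lk(uv)$ lies on the side of $v$, then $v$ is an inner vertex of $u$ and $u\notin\Lambda(v)$. Hence
\begin{equation}\label{budget}
4m=\sum_{u\ \mathrm{active}}\bigl(2k(u)+4p(u)\bigr).
\end{equation}

We group the triangles of $\Lambda(u)$ into discs, called \emph{pieces}. If $p(u)\leq 1$, the pieces are the star of the inner vertex, when there is one, and the remaining triangles taken separately. If $p(u)\geq 2$, then $k(u)\leq 4$. The boundary of the sum of all triangles of $\Lambda(u)$ is then a nonzero 1-cycle on at most four vertices, so it is a 3-cycle or a 4-cycle. The triangles therefore form a disc, and this disc is the only piece.

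Let $s(u)$ be the number of pieces. Put $\tau(u)=\sum(\ell-2)$, where $\ell$ runs over the lengths of their boundaries. A \emph{chord} is an edge shared by two pieces.

\begin{definition}
An active vertex $u$ is \emph{regular} if $\tau(u)\leq k(u)-2$, and \emph{singular} otherwise.
\end{definition}

A vertex with $p\geq 2$ is regular.

\begin{lemma}\label{shape}
(1) If $u$ is singular, then $\Lambda(u)$ is connected, and the components of $\lk(u)-\Lambda(u)$ are bounded by simple cycles. Either $k=5$ and their lengths are $(3,3)$, or $k=6$ and their lengths are $(3,3)$, $(3,4)$ or $(3,3,3)$. The number of edges of $\Lambda(u)$ between rim vertices is $9$ if $(k,p)=(5,0)$, at least $7$ if $(k,p)=(5,1)$, and at least $11$ if $k=6$.

(2) If $u$ is regular and $s\geq1$, then $\Lambda(u)$ has at most $s-1$ chords.
\end{lemma}

\begin{proof}[Proof of {\it(1)}]
We have $p\leq1$, so $\Lambda(u)$ has $\tau+2p$ triangles. Suppose first that $\Lambda(u)$ is connected. Its complementary regions are open discs, with boundary walks of lengths $\lambda_1,\dots,\lambda_\rho$, and every rim vertex lies on one of these walks. Euler's formula gives
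$$\tau+\sum_i(\lambda_i-2)=2k-4.$$
If $\rho=1$, then $\lambda_1\geq k$ and $\tau\leq k-2$. So $\rho\geq2$, each walk contains a cycle, and $\sum(\lambda_i-2)\leq k-3$. This forces $k\geq5$ and leaves only the listed lengths. A closed walk of length $3$ or $4$ which contains a cycle is simple. Euler's formula also shows that $\Lambda(u)$ has $3(k+p)-6-\sum(\lambda_i-3)$ edges, which gives the edge counts.

If $\Lambda(u)$ were disconnected, each component would have at most four vertices. By the computation above each component would satisfy $\tau\leq k-2$, and $u$ would be regular.
\end{proof}

\begin{proof}[Proof of {\it(2)}]
Otherwise there is a simple closed curve which runs once through each piece of a cyclic chain of pieces and crosses only chords. Each side of the curve contains an end of a chord, which is a rim vertex, and so it contains a point outside $\Lambda(u)$. This point is separated from the curve by uncrossed boundary edges of the pieces in the chain. Hence at least three such edges lie on each side. Their total number is at most $\tau$, so $\tau\geq 6>k-2$, a contradiction.
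\end{proof}

\begin{definition}
The \emph{polygons} of a regular vertex $u$ are the boundaries of its pieces. The polygons of a singular vertex $u$ are the cycles in Lemma \ref{shape} (1). Polygons of different vertices are regarded as different. A polygon $P$ of $u$ has length $\ell(P)$ and is spanned by a \emph{disc} as follows.

(a) If $u$ is singular, the disc is the cone $u*P$.

(b) If $u$ is regular and the piece is a triangle, the disc is that triangle.

(c) If $u$ is regular and the piece has inner vertices, the disc is the piece with its interior pushed slightly towards $u$. It meets the 1-skeleton of $X$ in $P$ and in one point on each edge from $u$ to an inner vertex.
\end{definition}

The discs of $u$ lie in the star of $u$, and their sum has the same boundary as the sum of the triangles of $\Lambda(u)$. Adding these triangles over all $u\in B$, we get the boundary $z_A$ of the union of the tetrahedra with all vertices in $A$. So the sum of the discs of all vertices in $B$ is a cycle homologous to $z_A$. The same holds with $A$ and $B$ exchanged, and $z_B$ is homologous to $z_A$.

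We call a vertex $x$ \emph{thin} if $\Lambda(x)$ is a single edge, and \emph{small} if $\Lambda(x)$ is a single edge or a single 2-simplex. Let $\gamma(x)$ be the number of polygons passing through $x$. They are polygons of the rim vertices of $x$. We identify a small sphere around $x$ with $\lk(x)$.

\begin{lemma}\label{small}
Let $x$ be small and let $r$ be a rim vertex of $x$. The vertices of $\lk(xr)$ on the side of $x$ span an arc $\alpha_r$, which may be a point only if $x$ is not thin. The discs of $r$ trace on $\lk(x)$ a path $\beta_r\subset r*\alpha_r$ joining the ends of $\alpha_r$, with one segment for each polygon of $r$ through $x$. If $r$ is singular, there is exactly one segment. If $r$ is regular, consecutive segments meet at chords of $\Lambda(r)$ ending at $x$.
\end{lemma}

\begin{proof}
The other vertices of the cycle $\lk(xr)$ are those of $\Lambda(x)-r$, so they form one vertex or one edge. This gives the first statement. The edges of $\alpha_r$ correspond to the triangles of $\Lambda(r)$ at $x$. If $r$ is regular, the pieces divide $\alpha_r$ into subarcs, some of which are then pushed towards $r$. If $r$ is singular, the complement of $\Lambda(r)$ has exactly one corner at $x$. So one polygon of $r$ passes through $x$, and its cone traces the path from one end of $\alpha_r$ through $r$ to the other end.
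\end{proof}

\section{Upper bounds for the weights of two competing cuts}

Let $\cY$ be a set of polygons of vertices in $B$. We call its members \emph{used}, and we call $\cY$ \emph{closed} if each edge lies on an even number of them. Let $Y$ be the graph formed by the used polygons, and let $T\subset A$ be its vertex set. All vertices in $T$ are active. Write $v$ and $e$ for the numbers of vertices and edges of $Y$, and put $\chi(\cY)=v-e+|\cY|$.

Let $H\subset B$ be the set of singular vertices having a used polygon. For $u\in H$, let $j(u)$ be the number of rim vertices of $u$ which lie in $T$. Let $D$ be the set of small vertices $x\in T$ such that all polygons through $x$ are used and $\gamma(x)+k(x)\leq6$. Define
\begin{align*}
W(\cY)={}&5v+\sum_{P\in\cY}(3\ell(P)-8)+2\sum_{u\in B\ \mathrm{regular}}p(u)\\
&-\sum_{x\in D}\bigl(13-2\gamma(x)-2k(x)\bigr)+\sum_{u\in H}\bigl(13-2j(u)\bigr)-2e(H).
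\end{align*}

\begin{proposition}\label{compete}
Suppose $\cY$ is closed, and the complement of the used discs has a 2-colouring in which the colour changes whenever a disc is crossed. Then there are two cuts which agree with the colouring outside $T\cup H$ and whose weights add up to at most $W(\cY)+8\chi(\cY)$.
\end{proposition}

\begin{proof}
Let $x\in D$. By Lemma \ref{small}, the used discs trace the paths $\beta_r$ on $\lk(x)$. Modulo $2$, the sum of these paths bounds a region made of the triangles of $\lk(x)$ with at least two vertices in $\Lambda(x)$, and the parts of the fans $r*\alpha_r$ between $r$ and $\beta_r$. The only vertices in this region are rim vertices of $x$ and neighbours of $x$ in $Y$. So all the other edges at $x$ start in the same colour. We give $x$ this colour.

The vertices outside $T\cup H$ lie on no used disc and are already coloured. Call the vertices of $(T-D)\cup H$ \emph{moving}. We get two cuts by giving all moving vertices the first colour, or all of them the second colour.

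An edge with two moving ends is crossing in neither cut, and an edge with one moving end is crossing in exactly one. An edge with no moving end can be crossing only if it lies in $Y$, or joins a vertex of $D$ to one of its rim vertices, or joins a regular vertex in $B$ to one of its inner vertices.

Now we place tokens on the edges. An edge gets
\begin{itemize}
\item one token for each end in $T-D$, if the edge is not in $Y$;
\item one token for each end in $D$, if the edge is in $Y$;
\item one token for each end in $H$;
\item two tokens if it joins a vertex of $D$ to one of its rim vertices;
\item two tokens if it joins a regular vertex in $B$ to one of its inner vertices.
\end{itemize}
Each edge has at least as many tokens as there are cuts in which it is crossing. An edge inside $H$, or from $u\in H$ to a rim vertex of $u$ in $T$, has two tokens to spare. Hence the sum of the two weights is at most
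$$\sum_{T-D}(13-\deg_Y)+\sum_{D}(\deg_Y+2k)+2\sum_{u\in B\ \mathrm{regular}}p(u)+\sum_H(13-2j)-2e(H).$$
The first two sums equal $13v-2e-\sum_D(13-2\deg_Y-2k)$. Each edge of $Y$ lies on at least two used polygons. So $\deg_Y(x)\leq\gamma(x)$, and
\begin{equation}\label{euler}
\sum_{P\in\cY}(3\ell(P)-8)\geq 6e-8|\cY|=8v-2e-8\chi(\cY).
\end{equation}
The proposition follows.
\end{proof}

\section{Lower bounds for the charges}

Let $\cY_B$ and $\cY_A$ be closed sets of polygons of vertices in $B$ and in $A$ respectively. From now on $T$, $H$ and $D$ denote the unions of the corresponding sets for $\cY_A$ and $\cY_B$. An \emph{$H$-edge} is a non-crossing edge with both ends in $H$. We write $[\,\cdot\,]$ for the indicator of a condition.

Give each $H$-edge the charge $2$, and give each active vertex $u$ the charge
\begin{align*}
&2k+4p-5[u\in T]-\sum_{\text{used }P\text{ of }u}(3\ell(P)-8)-2p\,[u\text{ regular}]\\
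&\qquad+(13-2\gamma-2k)[u\in D]-(13-2j)[u\in H].
\end{align*}
By \eqref{budget},
\begin{equation}\label{total}
\text{total charge}=4m-W(\cY_A)-W(\cY_B).
\end{equation}
We redistribute the charge by three rules.

(R1) A regular vertex gives $(c-1)/2$ to each thin vertex which lies on exactly $c\geq2$ of its polygons.

(R2) An active vertex $y\notin T$ gives $3/2$ to each of its rim vertices in $H$.

(R3) An $H$-edge gives $2/3$ to each $y\notin T$ having both ends of the edge as rim vertices.

A vertex of $H$ has $k-j\leq3$ rim vertices outside $T$, so each $H$-edge keeps a non-negative charge. Let $F(u)\in\frac16\mathbb{Z}$ be the final charge of an active vertex $u$. If $u$ is regular, let $g(u)$ be the amount it gives by (R1). Define
$$N(u)=\begin{cases}
2k+2p-5-(3\tau-2s)-g & \text{if $u$ is regular},\\
2k-5-\sigma-(13-2j)+\frac32(k-j) & \text{if } u\in H,\\
2k-5 & \text{if $u$ is singular and } u\notin H,
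\end{cases}$$
where $\sigma$ is the sum of $3\ell-8$ over the used polygons of $u$. For a regular vertex, $3\tau-2s$ is the sum of $3\ell-8>0$ over all its polygons. Also $13-2\gamma-2k>0$ on $D$. Hence $F(u)\geq N(u)$ for $u\in T$.

\begin{lemma}\label{basic}
$N(u)=-1$ if $u$ is thin, and $N(u)\geq0$ for every other active vertex.
\end{lemma}

\begin{proof}
Let $u$ be regular. If $s=0$, then $p=0$ and $N=2k-5$, and $k=2$ exactly when $u$ is thin. If $p\geq2$, there is one polygon, of length $\ell\leq k\leq4$, and $g=0$. So $N\geq7-\ell\geq3$.

In the other regular cases, Lemma \ref{small} shows that $g$ is at most the number of chords. So $g\leq s-1$ by Lemma \ref{shape} (2). If $p=0$, then $s=\tau$ and $N\geq2(k-2-\tau)\geq0$. If $p=1$, then $k\leq5$ and
\begin{equation}\label{pone}
N\geq(4-k+s)+3(k-2-\tau)\geq0.
\end{equation}

For a singular vertex outside $H$ the claim is clear. For $u\in H$ we have $N=\frac72k-18+\frac12j-\sigma$, and we apply Lemma \ref{shape} (1). If $k=5$, then either $\sigma=1$ and $j\geq3$, or $\sigma=2$ and $j=5$. So $N\geq0$. If $k=6$, then either $\sigma\leq3$ and $j\geq3$, or $\sigma=4$ and $j\geq4$, or $\sigma=5$ and $j=6$. So $N\geq1$.
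\end{proof}

\begin{lemma}\label{outside}
If $y$ is active and $y\notin T$, then $F(y)>0$.
\end{lemma}

\begin{proof}
Suppose $y$ has $h$ rim vertices in $H$, and they span $\varepsilon$ edges of $\Lambda(y)$. Then $F(y)\geq Q-\frac32h$, where $Q=N(y)+5+\frac23\varepsilon$. We show that $Q>\frac32h$. For $h\leq3$ this follows from Lemma \ref{basic}, since a thin vertex has $h\leq2$. Assume $h\geq4$.

\emph{Case 1: $y$ is regular and $p=0$.} Then $\Lambda(y)$ has $\tau\leq k-2$ triangles and $Q=2k-\tau-g+\frac23\varepsilon$. We may assume $\tau\geq1$. No vertex of $H$ is thin, and each edge of $\Lambda(y)$ lies in at most two of its triangles.

If $h=k$, then $g=0$ and $\varepsilon\geq3\tau/2$, so $Q\geq2h$.

If $h=k-1$, then $g\leq(\tau-1)/2$ and $\varepsilon\geq\tau/2$. Since $\tau\leq h-1$ and $h\leq5$,
$$Q\geq2h+\tfrac52-\tfrac76\tau\geq\tfrac16(5h+22)>\tfrac32h.$$

If $h=4$ and $k=6$, then at most two triangles contain both vertices outside $H$. So $g\leq\tau/2$ and $\varepsilon\geq(\tau-2)/2$. Since $\tau\leq4$, we get $Q\geq12-\frac32\tau+\frac13(\tau-2)>6$.

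\emph{Case 2: $y$ is regular and $p=1$.} Then $h\leq k\leq5$. If $\tau\leq k-3$, then $Q\geq8$ by \eqref{pone}, which suffices. If $\tau=k-2$, the polygons of $y$ have at least $(\tau+2s)-(s-1)=k+s-1$ distinct edges. For $h=k$ this gives $Q\geq5+\frac23h>\frac32h$. For $h=4$ and $k=5$, either $s\geq2$ and $\varepsilon\geq6-4$, or the only polygon is a pentagon and $\varepsilon\geq3$. So $Q\geq5+\frac43>6$.

\emph{Case 3: $p\geq2$.} Then $h\leq4$ and $Q\geq8$.

\emph{Case 4: $y$ is singular.} By the edge counts in Lemma \ref{shape} (1), $\varepsilon$ is at least $2$, $6$, $11$ for $h=4$, $5$, $6$ respectively. In each case $5+\frac23\varepsilon>\frac32h$.
\end{proof}

\begin{proposition}\label{positive}
Every active vertex $u$ has $F(u)\geq0$, and is within graph distance $6$ of an active vertex with $F>0$.
\end{proposition}

\begin{proof}
For the first statement, only a thin vertex $x\in T$ remains to be checked. By Lemma \ref{small} it receives $(\gamma-2)/2$ by (R1). Hence
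\begin{equation}\label{thin}
F(x)\geq\tfrac12(\gamma-4),\qquad\text{and}\qquad F(x)\geq7-\tfrac32\gamma\geq1\ \text{ if }x\in D.
\end{equation}
If $\gamma\leq3$, then the segments of the two paths $\beta_r$ form a bigon or a triangle. The used segments form a nonzero 1-cycle, so they are all used and $x\in D$. Thus $F(x)\geq0$ in all cases.

Now suppose $F=0$ at every active vertex within distance $6$ of $u$. Below we consider only active vertices, and distances are measured from $u$.

Within distance $6$, every vertex is in $T$ by Lemma \ref{outside}. Moreover every non-thin vertex has $N=0$, and every polygon of a regular vertex is used.

A singular vertex within distance $5$ has $N=0$, so it lies in $H$, and it has $j=k$. The proof of Lemma \ref{basic} shows that $k=5$ and both its polygons are used. Its charge is at least $N+4p$, so $p=0$. Call such a vertex a \emph{bowtie}.

So all polygons through a vertex within distance $4$ are used. A thin vertex there has $\gamma\geq5$ or lies in $D$, and both are excluded by \eqref{thin}.

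A regular vertex within distance $3$ therefore has $g=0$ and $N=0$, and so $p\leq1$. If $p=0$, then $0=2k-5-\tau\geq k-3$, so its complex $\Lambda$ is a single 2-simplex. If $p=1$, then $0=2k-3-3\tau+2s\geq3-k+2s$, so $k=5$ and it has a single polygon, a pentagon. Call a vertex of the last kind a \emph{wheel}.

In both cases there is only one polygon. By Lemma \ref{small}, a small vertex within distance $2$ then has $\gamma\leq3$. It lies in $D$ and has $F>0$, which is excluded.

So every vertex within distance $2$ is a bowtie or a wheel, and has $d\geq5$. The five rim vertices of a bowtie within distance $1$ would span at least $9$ edges, and \eqref{stable} would give $50+18\leq65$. Hence $u$ and its five rim vertices are wheels, and have $d=6$. The rim vertices span at least $5$ edges, and \eqref{stable} gives $60+10\leq65$, a contradiction.
\end{proof}

\section{Surface groups, cylinders, proofs of the theorems}

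\begin{proof}[Proof of Theorem \ref{group}]
Suppose $M$ has a triangulation with all degrees at most $13$. A subgroup of index two in a surface group is a surface group. So we can lift the triangulation to an orientable covering space $X$ with $\pi_1(X)\cong\pi_1(\Sigma)$, where $\Sigma$ is a closed orientable surface of positive genus. Choose maps $\phi:\Sigma\to X$ and $\psi:X\to\Sigma$ inducing inverse isomorphisms. Then $\psi\phi$ is homotopic to the identity. Call a compact 2-cycle in $X$ \emph{essential} if its image in $H_2(\Sigma;\mathbb{Z}_2)$ is nonzero.

We first show that every compact 2-cycle meets every loop an even number of times, so that its complement has a 2-colouring as in Proposition \ref{compete}. For $\eta\in H^1_c(X)$, write $\bar\eta$ for its image in $H^1(X)\cong H^1(\Sigma)$. Let $\xi\in H^1_c(X;\mathbb{Z})$ be dual to $\phi_*[\Sigma]$. For all $\theta\in H^1(X)$, with either integer or $\mathbb{Z}_2$ coefficients,
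$$\langle\phi^*(\bar\eta\cup\theta),[\Sigma]\rangle=\pm\langle\eta\cup\theta\cup\xi,[X]\rangle.$$
For $\eta=\xi$ the right side is an integer equal to its own negative. The cup product on $\Sigma$ is non-degenerate, so $\bar\xi=0$. Then the right side vanishes for every $\eta\in H^1_c(X;\mathbb{Z}_2)$, so $\bar\eta=0$. By Poincar\'e duality this is our claim.

Call a cut of finite weight essential if $z_A$ is essential. If a cut agrees, at all but finitely many vertices, with the colouring given by a compact cycle $Z$, then $z_A+Z$ bounds a compact chain. So essential cuts exist, and they remain essential when finitely many vertices change sides. Choose an essential cut of least weight $m$. It is stable.

The set of all polygons of vertices in $B$ is closed, and its discs form an essential cycle. Let $\cY_B$ be a minimal subset with these two properties. It has no nonempty proper closed subset, since that subset or its complement would be essential. Hence the 2-complex $K$ obtained from the graph $Y$ by attaching a 2-cell along each used polygon is connected and has $H_2(K;\mathbb{Z}_2)=\mathbb{Z}_2$.

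Choose $a,b\in H^1(\Sigma;\mathbb{Z}_2)$ with $a\cup b\neq0$. Their pullbacks under $K\to X\to\Sigma$ have nonzero product and zero squares, so they are linearly independent. Thus $\chi(\cY_B)=\chi(K)\leq0$. Choose $\cY_A$ in the same way.

The cuts given by Proposition \ref{compete} are essential. Hence $2m\leq W(\cY_A)$ and $2m\leq W(\cY_B)$, and the total charge is at most $0$ by \eqref{total}. But active vertices exist, so the total charge is positive by Proposition \ref{positive}. This is a contradiction.
\end{proof}

\begin{remark}
Borghini and Minian \cite{BM} also combine cup products with Euler's formula to count the cells of a 2-complex. An estimate of the type $\tau\leq k-2$, for the part of a link spanned by the opposite side, appears in \cite{LLN} for a pair of complementary 7-vertex tori.
\end{remark}

For the corollary we use the following consequence of Perelman's geometrization theorem, see \cite{MT}, and of the work of Kahn and Markovic \cite{KM}.

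\begin{SST}
The fundamental group of a closed orientable aspherical 3-manifold contains a surface group.
\end{SST}

\begin{proof}[Proof of Corollary \ref{free}]
Passing to a double cover, we may assume $M$ is orientable. By Theorem \ref{group}, no prime summand of $M$ is aspherical. So $\pi_1(M)$ is a free product of finitely many finite or infinite cyclic groups, and it is virtually free.
\end{proof}

In $E^3$ we replace the closed surface by a cross-section of a wide cylinder. This produces an error term near the boundary of the cylinder, which we have to control.

\begin{proof}[Proof of Theorem \ref{normal}]
Suppose every cell has at most $13$ faces. Realize the dual triangulation $X$ in $E^3$ so that each simplex lies in the union of the cells of its vertices. After rescaling, each simplex has diameter at most $1$.

Let $C_R$ be the open cylinder of radius $R$ around the vertical axis. Call a cut \emph{$R$-admissible} if the sufficiently low vertices of $C_R$ are in $A$ and the sufficiently high ones are in $B$. Let $m(R)$ be the least number of crossing edges contained in $C_R$, over all $R$-admissible cuts.

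The function $m(R)$ is non-decreasing. The cut given by a horizontal plane shows that $m(R)=O(R^2)$, by normality. Also $m(R)\to\infty$, since edge paths following widely spaced vertical lines are disjoint, and each contains a crossing edge.

Fix a large $R$ and a cut realizing $m(R)$. It satisfies \eqref{stable} for sets in $C_{R-2}$, so \S2 applies to the vertices there. Put
$$\delta=m(R)-m(R-50).$$
At most $\delta$ crossing edges in $C_R$ are not contained in $C_{R-50}$. So there are $O(\delta)$ active vertices in $C_{R-2}-C_{R-50}$. Here and below the implied constants are absolute.

Consider the polygons of the vertices in $B\cap C_{R-10}$. Call a set of them \emph{relatively closed} if every edge meeting $C_{R-20}$ lies on an even number of its members. Since $C_{R-20}$ is simply connected, the discs of such a set determine a 2-colouring of their complement in $C_{R-20}$. Call the set \emph{essential} if the two ends of this cylinder get different colours. This property is additive modulo $2$. The set of all these polygons is relatively closed and essential, because inside $C_{R-20}$ the sum of its discs differs from $z_A$ by the boundary of a bounded chain.

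Let $\cY_B$ be a minimal relatively closed essential set. As before, it has no nonempty proper relatively closed subset. So its graph $Y$ is connected, and there is at most one linear relation among its polygons. Hence $\chi(\cY_B)\leq2$. Choose $\cY_A$ in the same way. Define $T$, $H$ and $D$ as before, except that $D$ is restricted to $C_{R-30}$ and the sum of $p(u)$ in $W$ is restricted to $C_{R-10}$.

Only $O(\delta)$ edges of $Y$ lie on fewer than two used polygons, so \eqref{euler} holds up to $O(\delta)$. The two cuts in the proof of Proposition \ref{compete} are defined in $C_{R-20}$, and they are $(R-50)$-admissible. The comparison with tokens is made edge by edge, so it holds for the edges in $C_{R-50}$. We obtain
$$2m(R-50)\leq W(\cY_B)+O(\delta+1),$$
and similarly for $\cY_A$.

Each vertex contributes a bounded amount to \eqref{budget}, to $W$, and to the transfers (R1)--(R3). So \eqref{total} gives
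$$\sum_{u\in C_{R-40}\ \mathrm{active}}F(u)\leq4m(R-50)-W(\cY_A)-W(\cY_B)+O(\delta)\leq O(\delta+1).$$

The proofs in \S4 for a vertex $u$ involve only vertices within graph distance $9$ of $u$. Hence Proposition \ref{positive} holds for all active $u\in C_{R-40}$. The cylinder $C_{R-50}$ contains at least $m(R-50)/6$ active vertices, since every crossing edge has an active end. Each of them is within graph distance $6$ of a vertex with $F\geq1/6$, and a ball of radius $6$ has fewer than $13^7$ vertices. So the sum above is at least $m(R-50)/(36\cdot13^7)$.

Thus there is an absolute constant $c>0$ such that, for all large $R$,
$$m(R)-m(R-50)+1\geq c\,m(R-50).$$
Since $m(R)\to\infty$, it follows that $m(R)$ grows exponentially. This contradicts $m(R)=O(R^2)$.
\end{proof}

\begin{thebibliography}{LLN}

\bibitem[BM]{BM} E. Borghini and E. G. Minian, \emph{The covering type of closed surfaces and minimal triangulations}, J. Combin. Theory Ser. A 166 (2019), 1--10.

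\bibitem[DO]{DO} O. Delgado-Friedrichs and M. O'Keeffe, \emph{Isohedral simple tilings: binodal and by tiles with $\leq16$ faces}, Acta Cryst. A61 (2005), 358--362.

\bibitem[JR]{JR} W. Jaco and J. H. Rubinstein, \emph{PL minimal surfaces in 3-manifolds}, J. Differential Geom. 27 (1988), 493--524.

\bibitem[KM]{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012), 1127--1190.

\bibitem[KL]{KL} W. K\"uhnel and G. Lassmann, \emph{The rhombidodecahedral tessellation of 3-space and a particular 15-vertex triangulation of the 3-dimensional torus}, Manuscripta Math. 49 (1984), 61--77.

\bibitem[Ku]{Ku} R. Kusner, \emph{The number of faces in a minimal foam}, Proc. Roy. Soc. London Ser. A 439 (1992), 683--686.

\bibitem[LLN]{LLN} S. Lee, G. Lim and E. Nevo, \emph{The minimum size of the 3-dimensional torus}, arXiv:2611.15358.

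\bibitem[LS]{LS} F. Luo and R. Stong, \emph{Combinatorics of triangulations of 3-manifolds}, Trans. Amer. Math. Soc. 337 (1993), 891--906.

\bibitem[MT]{MT} J. Morgan and G. Tian, \emph{The geometrization conjecture}, Clay Math. Monographs 5, Amer. Math. Soc., 2014.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979), 127--142.

\bibitem[Th]{Th} W. Thomson (Lord Kelvin), \emph{On the division of space with minimum partitional area}, Phil. Mag. 24 (1887), 503--514.

\bibitem[WP]{WP} D. Weaire and R. Phelan, \emph{A counter-example to Kelvin's conjecture on minimal surfaces}, Phil. Mag. Lett. 69 (1994), 107--110.

\end{thebibliography}

\end{document}
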